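\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{conjintro}[thmintro]{Conjecture}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cL}{\mathcal{L}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\rH}{\mathrm{H}}\newcommand{\bT}{\mathbf{T}}\newcommand{\bL}{\mathbf{L}}
\newcommand{\sM}{\mathsf{M}}\newcommand{\fe}{\mathfrak{e}}\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\Det}{Det}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\ver}{ver}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\tr}{tr}

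\begin{document}
\title{On the non-commutative main conjecture for elliptic curves without $\mu=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be a semistable elliptic curve of conductor $N$, and let $p\geq5$ be a good ordinary prime with surjective mod $p$ representation. We prove the non-commutative Iwasawa Main Conjecture for $E$ over the cyclotomic $\Z_p$-extension of every finite Galois $p$-extension of $\Q$ unramified at $Np$. No $\mu$-invariant is assumed to vanish, and no Selmer group is assumed to be cotorsion. The main step is a formula for the Kurihara-type derivatives of Artin twists of $L(E,s)$, which we obtain without an Euler system for these twists.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Castella and Sano \cite{CS} showed that the refined form of Kurihara's conjecture on tame derivatives of $L(E,1)$ is equivalent to the Main Conjecture over $\Q$, formulated with determinants of arithmetic complexes. The link between the two is Kato's Euler system, which is available only over abelian fields. Here we establish such a link for twists by Artin representations of $p$-groups, and deduce the determinantal Main Conjecture over non-abelian $p$-extensions of $\Q$.

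\subsection{Main results}

\subsubsection{Artin twists}
Let $E/\Q$ be an elliptic curve with conductor $N$, newform $f=\sum a_nq^n$ and N\'eron periods $\Omega^\pm$. Let $p\geq5$ be a prime such that
\begin{gather}
\text{$E$ has good ordinary reduction at $p$,}\tag{ord}\label{ord}\\
\text{$G_\Q$ acts on $E[p]$ through all of $\mathrm{GL}_2(\F_p)$.}\tag{sur}\label{sur}
\end{gather}
Fix an isomorphism $\mathbb{C}\cong\mathbb{C}_p$, and let $v$ be the valuation with $v(p)=1$. Let $\alpha$ be the unit root of $x^2-a_px+p$, and $\nu$ the unramified character of $\Q_p^\times$ with $\nu(p)=\alpha/\sqrt p$. Let $\be$ be the standard character of $\mathbb{A}/\Q$. Uniformizers correspond to arithmetic Frobenius elements.

Let $S$ be a finite set of primes containing those dividing $Np$. For an Artin representation $\sigma$ of $G_\Q$ unramified outside $S$, put
\[
\cL_S(\sigma):=\gamma(\tfrac12,\sigma_p^\vee\otimes\nu^{-1},\be_p)\cdot\frac{L_S(E,\sigma,1)}{(\Omega^+)^{d^+}(\Omega^-)^{d^-}}.
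\]
Here $d^\pm$ are the dimensions of the eigenspaces of complex conjugation, $\gamma$ is the local $\gamma$-factor, and $L_S$ is the product of $\det(1-\ell^{-s}\mathrm{Frob}_\ell\mid V_pE\otimes\sigma)^{-1}$ over $\ell\notin S$. All the $L$-functions we use are entire, by solvable base change. For Dirichlet characters one recovers the values of the $S$-imprimitive Mazur--Swinnerton-Dyer $p$-adic $L$-function.

\subsubsection{The Main Conjecture}
Let $\Gamma=\Gal(\Q_\infty/\Q)$ be the Galois group of the cyclotomic $\Z_p$-extension. Put $\Lambda=\Z_p[[\Gamma]]=\Z_p[[T]]$, $\cO=W(\overline{\F}_p)$ and $\Lambda_\cO=\cO[[\Gamma]]$. Let $L/\Q$ be a finite Galois $p$-extension with group $G$, unramified outside $S$, and assume that
\begin{equation}\text{$L/\Q$ is unramified at the primes dividing $Np$.}\tag{unr}\label{unr}\end{equation}
Then $\Lambda[G]$ is the Iwasawa algebra of $\Gal(L\Q_\infty/\Q)$. The Selmer complex
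\[
C_S:=\mathrm{Cone}\bigl(\mathbf{R}\Gamma(\Z[1/S],T_pE\otimes\Lambda[G])\to\mathbf{R}\Gamma(\Q_p,T_p\widetilde E\otimes\Lambda[G])\bigr)[-1]
\]
is perfect of Euler characteristic zero. By \eqref{sur}, it is represented by a square matrix $M$ over $\Lambda[G]$, placed in degrees $1$ and $2$. For a representation $\rho$ of $G$, write $\Det_\rho(M)=\det\rho(M)$.

\begin{conjintro}[Non-commutative Main Conjecture]\label{conj}
The complex $C_S\otimes_\Lambda\Lambda_\cO$ is represented by a square matrix $M$ over $\Lambda_\cO[G]$ such that
\[
\kappa\bigl(\Det_\rho(M)\bigr)=\cL_S(\rho\otimes\kappa)
\]
for every representation $\rho$ of $G$ and every finite order character $\kappa$ of $\Gamma$.
\end{conjintro}

If $C_S$ has torsion cohomology, the class of $M$ in $K_1$ of the localized Iwasawa algebra is a non-commutative $p$-adic $L$-function whose boundary is the class of $C_S$. This is the conjecture of Coates--Fukaya--Kato--Sujatha--Venjakob \cite{CFKSV}, in the form given in \cite{FK}. Conjecture~\ref{conj} makes sense without that hypothesis.

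\subsubsection{Results}

\begin{thmintro}\label{main}
Let $E$ be semistable, and let $p\geq5$ satisfy \eqref{ord} and \eqref{sur}. Then Conjecture~\ref{conj} holds for every finite Galois $p$-extension $L/\Q$ satisfying \eqref{unr}.
\end{thmintro}

For semistable curves, \eqref{sur} holds for all $p\geq11$ by Mazur's theorem. The rank, the Tate--Shafarevich group and the Tamagawa numbers are unrestricted, and $p$ may be anomalous.

\begin{corintro}\label{cor}
Keep the hypotheses of Theorem~\ref{main}.
\begin{itemize}
\item[(i)] For every irreducible Artin representation $\sigma$ of $\Gal(L\Q_\infty/\Q)$,
\[L(E,\sigma,1)\neq0\iff\rH^1_f(\Q,V_pE\otimes\sigma)=0.\]
\item[(ii)] If $F\subset L$ and $L(E/F,1)\neq0$, then the $p$-part of the Birch--Swinnerton-Dyer formula holds for $E/F$.
\end{itemize}
\end{corintro}

\begin{proof}
The local factors relating $\cL_S(\sigma)$ to $L(E,\sigma,1)$ are nonzero. The rational specialization of $C_S$ at $\sigma$ has first cohomology $\rH^1_f(\Q,V_pE\otimes\sigma)$. This gives (i). Taking $\rho=\Ind_F^\Q1$ and cancelling Euler factors gives the classical Main Conjecture for $E/F$. Its period $(\Omega^+)^{[F:\Q]}$ is that of $E/F$ up to a $p$-adic unit, so (ii) follows from \cite[Thm.~4.1]{Gr}.
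\end{proof}

We do not treat ramification at $Np$ or $p$-adic Lie extensions of higher dimension, and we prove nothing about the vanishing of $\mu$-invariants.

\subsection{Outline of the proofs}
Write $\xi(\rho)=\Det_\rho(M)$ for any $M$ representing $C_S$. There are three steps.
\begin{itemize}
\item[(A)] We construct $p$-adic $L$-functions $\theta(\rho)$ and prove the non-abelian congruences between them (Theorem~\ref{thm:an}). Over $F=L^H$, the $L$-value is the $f$-component of a product of two forms of weight one. We extract it with the determinant of a $G$-equivariant matrix of Hecke operators. This writes it as a limit of sums over the $H$-fixed points of finite $G$-sets.
\item[(B)] From (A) and a theorem of Wan, we deduce that $\theta$ and $\xi$ agree up to units after multiplying over the Galois conjugates of $\rho$, and over $E$ and a quadratic twist (Proposition~\ref{prop:norm}).
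\item[(C)] We separate the factors in (B) by twisting with characters ramified at Kolyvagin primes. Three of these primes are chosen to produce a branch of the zero locus of $\xi$ that stays away, modulo $p$, from the zeros of the unwanted factors. Then $\theta$ must vanish along this branch. It follows that all Kurihara derivatives of $\theta(\rho)$ and $\xi(\rho)$ have the same ratio (Theorem~\ref{thm:der}).
\end{itemize}
A suitable derivative of $\xi(\rho)$ is nonzero modulo $p$, even if $\xi(\rho)$ is not. It replaces the hypothesis $\mu=0$ in the passage from congruences to $K_1$.

\subsection{Comparison to previous works}

\subsubsection{On the Main Conjecture}
For $G=1$, Theorem~\ref{main} is due to Kato \cite{Ka} and Skinner--Urban \cite{SU}. For the Tate motive over totally real fields, the non-commutative conjecture was proved, assuming $\mu=0$, by Ritter--Weiss \cite{RW} and Kakde \cite{Kak}. For elliptic curves there are results in the CM case \cite{BV,Bo2}, and partial congruences over false Tate curve extensions \cite{Bo1,DW}. An equivariant conjecture for Heegner points is studied in \cite{CS2}. The implication ``$\Rightarrow$'' in Corollary~\ref{cor}(i) is due to Kato when $\dim\sigma=1$. See \cite{BDR,DR} for results on certain $\sigma$ of dimension $2$ and $4$. Here $\dim\sigma$ can be any power of $p$.

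\subsubsection{On the methods}
The reduction to congruences follows the strategy of Burns and Kato, and counting fixed points in Fourier coefficients comes from \cite{RW,Kak}. Hida's Rankin--Selberg method \cite{Hi} was applied to non-abelian congruences in \cite{Bo1}. The determinant in (A) is an equivariant version of the one in Tate's theorem on complete intersections (see \cite{dSRS}). The derivatives in (C) are modelled on those of Kurihara \cite{Ku} and Mazur--Rubin \cite{MR}. Our limits over auxiliary primes are in the spirit of \cite{Sw,KN}.

\section{Non-abelian congruences}

\subsection{Preliminaries}\label{ss:fam}

Let $R$ be a $p$-adically complete local domain of characteristic $0$, with $R/p$ a domain, and let $\varphi$ be a lift of Frobenius. On Iwasawa algebras over $\cO$, we let $\varphi$ raise group elements to the $p$-th power.

A \emph{family} over $R$ is a collection $u_H\in R[H^{\rm ab}]$, for $H\leq G$, such that $\chi(u_H)=u(\Ind_H^G\chi)$ for a function $\rho\mapsto u(\rho)$ that is multiplicative in direct sums. A square matrix $M$ over $R[G]$ defines a family $\Det(M)$. Put $\varpi=\zeta_{p|G|}-1$. Irreducible representations of $G$ are monomial, and $\Ind_{H'}^H1$ is a sum of characters when $[H:H']=p$. Hence every family satisfies
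\begin{equation}\label{cong}
u(\rho)\equiv u(1)^{\dim\rho}\pmod\varpi.
\end{equation}
For $[H:H']=p^k$, let $\ver:R[H^{\rm ab}]\to R[H'^{\rm ab}]$ be the transfer on groups and $\varphi^k$ on $R$. Consider the following conditions on a collection $(u_H)$.
\begin{itemize}
\item[(T)] If $[H:H']=p$, then $u_{H'}-\ver(u_H)$ is a trace for the action of $H/H'$ on $R[H'^{\rm ab}]$.
\item[(P)] If $A$ is central in $Z\leq G$, then the function $q\mapsto\ver(u_{\langle A,q\rangle})\in R[A]$ on $Z/A$ is an $R[A]$-linear combination of permutation characters.
\end{itemize}
Call a family $u$ \emph{coherent} if it satisfies (T), and $(c_H\Det(x)_Hu_H)_H$ satisfies (P) for some $c_H\in R^\times$ and $x\in R[G]^\times$.

For a family of units, define $\bL(u)\in R[1/p][\mathrm{Conj}\,G]$ by
\[
\tr\rho(\bL(u))=p^{-1}\log\bigl(u(\rho)^p/\varphi(u(\psi^p\rho))\bigr),
\]
where $\psi^p$ is the Adams operation and $\varphi$ fixes $\mu_{p^\infty}$. We use two standard facts about this Oliver--Taylor logarithm (see \cite[Ch.~6]{Ol}, \cite[\S3]{CPT}, \cite[\S5]{Kak}). First, if $M$ is invertible, then $\Det(M)$ satisfies (T) and $\bL(\Det M)$ has coefficients in $R$. Second, for $R=\Lambda_\cO$, every element of $R[\mathrm{Conj}\,G]$ mapping to $0$ in $R[G^{\rm ab}]$ equals $\bL(\Det x)$ for a unit $x$ mapping to $1$ in $R[G^{\rm ab}]$.

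\begin{prop}\label{prop:K1}
Let $u$ be a family of units over $R$.
\begin{itemize}
\item[(a)] If $u$ is coherent, then $\bL(u)$ has coefficients in $R$.
\item[(b)] If $R=\Lambda_\cO$, $u$ satisfies {\rm(T)}, and $\bL(u)$ has coefficients in $R$, then $u=\Det(x)$ with $x\in R[G]^\times$.
\end{itemize}
\end{prop}

\begin{proof}
(a) We may assume that $u(1)=1$ and that $(c_Hu_H)$ satisfies (P). Write $\log u(\rho)=|G|^{-1}\sum_g\lambda(g)\tr\rho(g)$ with $\lambda$ a class function. Then $\log u_H=|H|^{-1}\sum_{h\in H}\lambda(h)h$, and the class of $g$ has coefficient
\[
l_g=|Z_G(g)|^{-1}\Bigl(\lambda(g)-p^{-1}\sum_{h^p=g}\varphi\lambda(h)\Bigr)
\]
in $\bL(u)$. Let $g\neq1$, and put $A=\langle g\rangle$ and $Z=Z_G(g)$. The function $X$ in (P) is a unit of the ring $\mathcal R$ spanned over $R[A]$ by the rational-valued virtual characters of $Z/A$. This ring has a Frobenius lift $\Psi$, given by $\psi^p$, $\varphi$ and $a\mapsto a^p$. So $Y=p^{-1}\log(X^p/\Psi X)$ lies in $\mathcal R$, and its average over $Z/A$ lies in $R[A]$.

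The constants $c_H$ affect only the coefficient of $1\in A$. Ignoring them, $Y(1)$ has $g$-coefficient $\lambda(g)/|A|$. For $q$ of order $p^k>1$,
\[
Y(q)=(p^k|A|)^{-1}\sum_c\varphi^k\lambda(c)\,c^{p^k},
\]
where $c\in Z$ runs over the elements whose image generates $\langle q\rangle$. The $g$-coefficient of the average is therefore
\[
|Z|^{-1}\Bigl(\lambda(g)+(1-p^{-1})\sum_{k\geq1}\sum_{c^{p^k}=g}\varphi^k\lambda(c)\Bigr)=l_g+\sum_{k\geq1}\sum_{[c]}\varphi^k(l_c),
\]
where $[c]$ runs over the $Z$-conjugacy classes with $c^{p^k}=g$. Descending induction on the order of $g$ gives $l_g\in R$. The coefficients of $\bL(u)$ sum to $0$, so $l_1\in R$ too.

(b) Divide by the determinant of a lift of $u_G$, and then use the second fact above. This reduces us to $u_G=1$ and $\bL(u)=0$. Then $\log u(\rho)=p^{-k}\varphi^k\log u(\psi^{p^k}\rho)=0$ for large $k$, so $u(\rho)\in\mu_{p^\infty}$. By Fourier inversion $u_H\in\Z[H^{\rm ab}]$, and by Parseval's formula $u_H\in H^{\rm ab}$. The coefficient of $1$ in a trace is divisible by $p$, so (T) gives $u_H=1$ by induction on $[G:H]$.
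\end{proof}

The rest of this section proves the following result, in which $E$ need not be semistable.

\begin{thm}\label{thm:an}
Assume \eqref{ord}, \eqref{sur} and \eqref{unr}.
\begin{itemize}
\item[(a)] There is a coherent family $\theta$ over $\Lambda_\cO$ with $\kappa(\theta(\rho))=\cL_S(\rho\otimes\kappa)$ for all $\rho$ and $\kappa$.
\item[(b)] Let $K$ be an imaginary quadratic field, unramified outside $S$ and split at $p$, and let $\Gamma_K$ be the Galois group of its $\Z_p^2$-extension. Suppose that the values $\cL_S(\Ind_K^\Q\eta)$, for $\eta$ of finite order on $\Gamma_K$, are interpolated by an element of $\cO[[\Gamma_K]]$ not divisible by $p$. Then there is a family $\theta^{(2)}$ over $\cO[[\Gamma_K]]$ with $\eta(\theta^{(2)}(\rho))=\cL_S(\rho\otimes\Ind_K^\Q\eta)$.
\end{itemize}
\end{thm}

We need auxiliary characters, which we find by the method of Ash--Stevens \cite{AS}.

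\begin{lemma}\label{lem:aux}
For either sign, there are a prime $r\notin S$ and a character $\chi$ of conductor $r$ and of that sign such that $\cL_S(\chi)\in\cO^\times$, $p\nmid a_r$, and $r\equiv-1$ modulo every prime in $S$.
\end{lemma}

\begin{proof}
Let $\phi_0:\mathrm{Div}^0(\mathbb{P}^1(\Q))\to\F_p$ be the modular symbol of $E$ of the given sign, which is nonzero by \eqref{ord} and \eqref{sur}. Put $(V_q\phi)(D)=\phi(qD)$. Modulo $p$ and up to a unit, Birch's formula gives $\cL_S(\chi)=\sum_b\chi^{-1}(b)\phi\{0,b/r\}$. Here $\phi=\prod_{q\in S}P_q(V_q)\phi_0$ for certain nonzero polynomials $P_q$ over $\F_p$. By \eqref{sur}, a nonzero symbol with the Hecke eigenvalues of $E$ cannot vanish on the closed cycles of a congruence subgroup.

We have $\phi\neq0$. Indeed, if $P_q(V_q)$ kills a symbol, then its translates by $V_q^{\Z}$ span a finite-dimensional space. The symbol is then fixed by the upper unipotent matrices over $\Z[1/q]$, and by the lower ones over a nonzero ideal. These generate a congruence subgroup \cite{Vas}, and the symbol vanishes on its cycles because the generators are parabolic.

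Let $\phi$ have level $\Gamma_0(N')$, with $N'$ divisible by all primes in $S$, and suppose the lemma fails. For every prime $r\equiv-1\pmod{N'}$ with $p\nmid a_r$, the value $\phi\{0,b/r\}$ is then independent of $b$ prime to $r$, since $p\nmid r-1$. It is $0$, because $\left(\begin{smallmatrix}1&0\\1+r&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&-1\\0&1\end{smallmatrix}\right)$ sends $0$ to $1/r$. Now take $\gamma\in-\Gamma_1(N')$ with $\gamma0\neq0$. By Chebotarev's theorem and \eqref{sur}, left multiplication by a lower unipotent matrix in $\Gamma_1(N')$ makes its lower right entry such a prime. Hence $\phi\{0,\gamma0\}=0$ for all these $\gamma$, a contradiction.
\end{proof}

Apply the lemma to get an odd character $\chi_0$, and add its conductor to $S$. Then do the same for an even character $\chi_1$. Both $\cL_S(\chi_0)$ and $\cL_S(\chi_1)$ are units for the enlarged set. The two new Euler factors are units of $\Lambda[G]$, so it suffices to prove Theorem~\ref{thm:an}(a) for this set.

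\subsection{A Rankin--Selberg computation}

Let $F=L^H$, and let $\chi$ be a character of $H$, viewed as a Hecke character of $F$. We define a quadratic algebra $\mathcal K$ and a Hecke character $\mu$ of $\mathcal K\otimes F$ in each case of Theorem~\ref{thm:an}.
\begin{itemize}
\item[(a)] $\mathcal K=\Q\times\Q$ and $\mu=(\chi\cdot\eta\circ\mathrm N,\ \chi_0\circ\mathrm N)$, where $\eta$ is $\chi_1$ or a finite order character of $\Gamma$.
\item[(b)] $\mathcal K=K$ and $\mu=(\chi\circ\mathrm N_{FK/F})(\eta\circ\mathrm N_{FK/K})$.
\end{itemize}
Let $\pi_1$ be the automorphic induction of $\mu$ to $\mathrm{GL}_2/F$. Its central character $\omega$ is totally odd.

For a Hilbert modular form $g$ of parallel weight $k$, let $a(y;g)$ be $|y|^{-k/2}$ times the finite part of its Whittaker function at $\mathrm{diag}(y,1)$. The archimedean factors are normalized to be $y^{k/2}e^{-2\pi y}$. Put $S'=S\smallsetminus\{p\}$, and let $D$ be a high power of $\prod_{q\in S'}q$.

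\begin{lemma}\label{lem:RS}
There are weight one forms $g_1\in\pi_1$ and $g_2\in\pi(1,\omega^{-1})$, whose expansions have no constant terms, with
\[
a(y;g_1)=\mathbf 1_{\cO_{F,S}^\times}(y_S)\sum_{\mathrm N\mathfrak A=(y^S)}\mu(\mathfrak A),\qquad
a(y;g_2)=\mathbf 1_{\cO_{F,p}^\times}(y_p)\sum_{\mathfrak c\mid(y^S)}\omega^{-1}(\mathfrak c)\sum_t\omega^{-1}(t)\be(-\mathrm{Tr}\,t).
\]
Here $\mathfrak A$ runs over integral ideals of $\mathcal K\otimes F$, and $t$ over the classes in $F_{S'}^\times/(1+D\cO_{F,S'})$ with $Dt$ and $y_{S'}/Dt$ integral. The component $g_f$ of $g=g_1g_2$ along the base change of $f$ satisfies
\[
\lim_k a(p^{k!};g_f)=C_F\cdot\cL_S(\Ind_{\mathcal K\otimes F}^\Q\mu),
\]
where $p^{k!}$ is placed at the primes above $p$, and $C_F$ is independent of $\mu$ and $D$. Moreover
\[
v(C_\Q)=-v\Bigl((1-\alpha^2)\frac{L_{S'}(1,\Ad f)}{\pi\Omega^+\Omega^-}\Bigr).
\]
\end{lemma}

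\begin{proof}
The form $g_1$ exists because Kirillov models contain all compactly supported functions. Such local components also force the constant terms to vanish. Write $n(x)$, $\bar n(x)$ for the upper and lower unipotent matrices, and $w$ for the Weyl element. Let $g_2$ be the Eisenstein series of the following section $\otimes h_v$.
\begin{itemize}
\item For $v\nmid S$ finite, $h_v$ is spherical with $h_v(1)=L_v(1,\omega)$.
\item For $v\mid S'$, $h_v$ is supported on $B\bar n(D\cO_v)$, and $h_v(\bar n(x))$ is constant there with total mass $1$.
\item For $v\mid p$, $h_v$ is supported on the big cell, and $h_v(wn(x))$ has Fourier transform $\omega\mathbf 1_{\cO_v^\times}$.
\end{itemize}
The local coefficient is $\omega^{-1}(y)\int h_v(wn(x))\be(-\mathrm{Tr}\,xy)\,dx$, and $h_v(wn(x))=\omega^{-1}(x)|x|^{-1}h_v(\bar n(1/x))$. Putting $t=xy$ gives the formula for $g_2$, as the shells with $Dt\notin\cO_v$ contribute nothing.

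Now pair $g$ with a vector of the base change of $f$ having Whittaker function $\otimes W_v'$. We use Tamagawa measures, and the local pairings $\int W_vW_v'\,dy/|y|$ on Kirillov models. By \cite[\S19]{Ja} and \cite[Prop.~6]{Wal}, the product over $v\mid S\infty$ of the local pairings of $g_f$ with $W'_v$ equals
\[
\frac{L_S(\frac12,f_F\times\pi_1)}{2L_S(1,\Ad f_F)}\prod_{v\mid S\infty}Z_v,\qquad Z_v=\int_{ZN\backslash \mathrm{GL}_2(F_v)}W_v'W_{1,v}h_v.
\]
For $v\mid S'$, the form $g$ is invariant under $\mathrm{diag}(\cO_v^\times,1)$. So $W_v'=\mathbf 1_{\cO_v^\times}/\mathrm{vol}(\cO_v^\times)$ represents evaluation at $y_v=1$, and $Z_v=1$ for large $D$.

For $v\mid p$, the limit over $k$ extracts the germ $\nu(y)|y|^{1/2}$ at $y=0$. This functional is evaluation at the identity in the induced model. It is represented by a section $W_v'$ with small support about the identity. Such a section is fixed by a large compact subgroup of $N$, and $wW_v'$ has Kirillov function $e_v\nu(y)|y|^{1/2}$ on a large lattice, with $e_v$ independent of $\mu$. Integration against $h_v(wn(x))$ multiplies the Kirillov function of $W_{1,v}$ by $\omega(-y)$. The local functional equation then gives
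\[
Z_v=e_v\,\mathrm{vol}(\cO_v^\times)\,\gamma(\tfrac12,\pi_{1,v}^\vee\otimes\nu^{-1}).
\]
The factors at $\infty$ do not depend on $\mu$, so inductivity of $\gamma$-factors gives the limit formula.

Let $F=\Q$. Pairing with $\nu|\cdot|^{1/2}\mathbf 1_{\Z_p}$ and using the functional equation gives $e_p=(1-\alpha^2p^{-2})/(1-p\alpha^{-2})$. Also $L_p(1,\Ad f)^{-1}=(1-\alpha^2p^{-2})(1-p^{-1})(1-\alpha^{-2})$. At $\infty$ the local pairing is $(4\pi)^{-2}$, and $Z_\infty=(8\pi)^{-1}$ up to a power of $i$. These give $v(C_\Q)$.
\end{proof}

\subsection{An equivariant projector}

Let $R_L$ be the universal ring for deformations of $E[p]|_{G_L}$ that are unramified outside $S$, have cyclotomic determinant, and have an unramified rank one quotient at each prime above $p$. The group $G$ acts on $R_L$, which is generated by traces. Choose primes $\ell_1,\dots,\ell_n\notin S$ split completely in $L$, and let $\cP$ be the free $G$-set of primes above them. For a suitable choice, the equivariant map
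\[
\Z_p[[x_P:P\in\cP]]\to R_L,\qquad x_P\mapsto\tr\rho^{\rm univ}(\mathrm{Frob}_P)-a_{\mathrm NP},
\]
is surjective. Its kernel $I$ vanishes at $x=0$, the point given by $T_pE$.

Put $W=\mathrm{ad}^0(T_pE)\otimes\Q_p/\Z_p$. The quotient of $\Z_p^\cP$ by the linear parts of $I$ is dual to the ordinary Selmer group $\rH^1_{\rm ord}(L,W)$, with no condition at $S'$. Since $W^{G_L}=0$, its $G$-coinvariants are dual to $\rH^1_{\rm ord}(\Q,W)$. (The condition at $p$ descends, because the ordinary line is unique and $p$ is unramified in $L$.)

The Bloch--Kato formula for the adjoint \cite{Wi2,DFG} says that the Selmer group of $W$ which is finite at $p$ and unrestricted at $S'$ has length $v(L_{S'}(1,\Ad f)/\pi\Omega^+\Omega^-)$. The finite condition has colength at most $v(1-\alpha^2)$ in the ordinary one \cite[Ch.~1]{Wi2}. Hence $\rH^1_{\rm ord}(\Q,W)$ has length at most $-v(C_\Q)$.

Fix $P_i\mid\ell_i$. Choose $r_{P_1},\dots,r_{P_n}\in I$ whose linear parts generate the image of $I$ in the coinvariants $\Z_p^n$, and write $r_{P_i}=\sum_Qm_{P_i,Q}x_Q$. Extend $r$ and $m$ to all of $\cP$ by equivariance. For $F=L^H$, identify the variables along $H$-orbits, and define a matrix indexed by $H\backslash\cP$ by
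\[
(m_F)_{HP,HQ}=\sum_{Q'\in HQ}m_{P,Q'}.
\]
By construction,
\begin{equation}\label{bottom}
v\bigl(C_\Q\det m_\Q(0)\bigr)\leq0.
\end{equation}

\begin{prop}\label{prop:count}
Let $\eta$ be $\chi_1$, or the tautological character of $\Gamma$ or $\Gamma_K$, and let $R$ be $\cO$, $\Lambda_\cO$ or $\cO[[\Gamma_K]]$ accordingly. There are elements $v_H\in R[H^{\rm ab}]$ satisfying {\rm(T)} and {\rm(P)} whose values at finite order characters are
\[
C_F\det m_F(0)\cdot\cL_S(\Ind_{\mathcal K\otimes F}^\Q\mu).
\]
\end{prop}

\begin{proof}
Conditions (T) and (P) are closed, so we may replace $\Gamma$ or $\Gamma_K$ by a finite quotient. Then only finitely many forms $g$ occur. Each has weight two, trivial character and level $\Gamma_0(p^r)$ at $p$. Decompose $g=\sum g_\pi$ into eigensystems outside $S$. The limits $\lim_ka(p^{k!};g_\pi)$ exist, as they are given by Hida's projector.

Add finitely many split primes to $\cP$, and extend $m$ by an identity block. We can arrange that any of these $\pi$ with $x_P(\pi):=a_\pi(HP)-a_{\mathrm NP}$ a non-unit for all $P\in\cP$ has $\bar\rho_\pi|_{G_L}\cong E[p]$. Suppose such a $\pi$ has nonzero limit. Then it is cuspidal and ordinary, so $\rho_\pi|_{G_L}$ is a point of $R_L$ by \cite{Wi1}. Thus the original block of $m_F(x(\pi))$ kills the vector of original coordinates. Either its determinant is $0$, or that vector is $0$. In the latter case $\rho_\pi|_{G_L}\cong V_pE$, and so $\pi=f_F$ because $|H|$ is odd.

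Let $m^{(k)}$ be an equivariant matrix of polynomials in $T_P=x_P+a_{\mathrm NP}$, with non-negative integer coefficients, such that
\[
m^{(k)}_{P,Q}\equiv(1-x_P^{k!})\cdot(m_{P,Q}\text{ truncated in degree }k)\pmod{p^k}.
\]
Letting $T_{HP}$ act as a Hecke operator, we obtain
\begin{equation}\label{limit}
\lim_ka\bigl(p^{k!};\det(m_F^{(k)})\,g\bigr)=\det m_F(0)\cdot\lim_ka(p^{k!};g_f).
\end{equation}
For $F=L$, expand the $k$-th term on the left completely. It becomes a sum over a finite $G$-set $\mathcal X$, whose elements consist of:
\begin{itemize}
\item a permutation $s$ of $\cP$, and for each $P$ a monomial of $m^{(k)}_{P,sP}$, counted with multiplicity;
\item for each $P$, a term $T(P^{j_P})$, counted with multiplicity, in the expansion of the resulting power of $T_P$;
\item totally positive $\beta_1,\beta_2\in L$ with $\beta_1+\beta_2=1$;
\item a term $\mathfrak A$ of $a(\beta_1y;g_1)$ and a term $(\mathfrak c,t)$ of $a(\beta_2y;g_2)$, where $y=p^{k!}\prod P^{j_P}$.
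\end{itemize}
The corresponding expansion over $F=L^H$ is indexed by $\mathcal X^H$. Indeed, an $H$-equivariant permutation amounts to a permutation $\bar s$ of $H\backslash\cP$ together with one summand of each entry $(m_F)_{HP,\bar sHP}$, and $\mathrm{sgn}(s)=\mathrm{sgn}(\bar s)$ since $|H|$ is odd. Invariant ideals prime to $S$ descend to $F$. So do invariant classes $t$, since $1+D\cO_{L,S'}$ has pro-order prime to $p$.

Over $F$, the term of $x\in\mathcal X^H$ is the value at $\chi$ of $\mathrm{sgn}(s)\,w_F(x)\,\mathrm{rec}_F(z(x))\in R[H^{\rm ab}]$. Here $z(x)$ is an id\`ele formed from $\mathfrak A,\mathfrak c,t$. The factor $w_F(x)$ is a product of values of $\eta$, $\chi_0$ and the quadratic character of $\mathcal K$ at norms, and of $\be$ at a trace. Passing to $H'\leq H$ raises $w_F(x)$ to the power $[H:H']$, and applies the transfer to $\mathrm{rec}_F(z(x))$. In other words, it applies $\ver$ to the term.

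So if $v_H^{(k)}$ is the sum of the terms over $\mathcal X^H$, then $\ver(v_H^{(k)})$ is the part of $v_{H'}^{(k)}$ indexed by $\mathcal X^H\subset\mathcal X^{H'}$. Decomposing $\mathcal X^{H'}$ into $H/H'$-orbits gives (T). Decomposing $\mathcal X^A$ into $Z/A$-orbits, on which the terms are constant, gives (P). Now let $k\to\infty$, and use \eqref{limit} and Lemma~\ref{lem:RS}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:an}}
The elements $v_H$ interpolate $c_H$ times the required values. In case (b) $c_H=C_F\det m_F(0)$, and in case (a) there is an extra factor $\cL_S(\Ind_H^G1\otimes\chi_0)$. In either case $c_H$ is independent of $\eta$ and $\chi$.

To study $c_H$, take $\eta=\chi_1$ in case (a), and $\eta$ tautological in case (b). Then the augmentation $1(v_G)$ is $c_G$ times an element of $R$ not divisible by $p$. Together with \eqref{bottom}, this gives $c_G\in\cO^\times$. If $[H:H']=p$, then (T) gives $1(v_{H'})\equiv1(v_H)^p\pmod p$, while Artin formalism gives
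\[
c_H^p\cdot1(v_{H'})=c_{H'}\prod_{\chi\in\widehat{H/H'}}\chi(v_H).
\]
By induction, $c_{H'}\in\cO^\times$ and $c_{H'}\equiv\varphi(c_H)\pmod p$. For tautological $\eta$, the elements $c_H^{-1}v_H$ are therefore integral and still satisfy (T). They form the required families.\qed

\section{Kurihara derivatives}

\subsection{Preliminaries}

From now on $E$ is semistable. By Ribet's theorem \cite{Ri}, $E[p]$ is ramified at some $\ell_0\mid N$. Choose an imaginary quadratic field $K$, of odd discriminant $-D_K$, in which $\ell_0$ is inert and the other primes of $S$ split. Enlarging $S$ multiplies both sides of Conjecture~\ref{conj} by the same nonzero Euler factors, so we add to $S$ the primes dividing $D_K$.

For $A\in\{E,E^K\}$, let $\theta^A$ be the family of Theorem~\ref{thm:an}(a). Let $\xi^A=\Det(M)$, with $M$ representing the Selmer complex of $A$. We omit the superscript $E$, and write $\doteq$ for equality up to a unit.

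We use the following theorem of Wan \cite[Thm.~3]{Wan} (see also \cite[\S3]{BCS}). Let $F$ be totally real, with $p\geq5$ unramified. Let $F'/F$ be a CM extension, ramified at some finite prime, in which the primes above $p$ and those ramified over $\Q$ split. Let $g$ be an ordinary newform over $F$ of weight two, trivial character and level $\mathfrak n^+\mathfrak n^-$, with $\mathfrak n^+$ split and $\mathfrak n^-$ inert and squarefree. Assume that:
\begin{itemize}
\item the number of primes dividing $\mathfrak n^-$ has the parity of $[F:\Q]$, and $\bar\rho_g$ is ramified at each of them;
\item $\bar\rho_g$ is absolutely irreducible over $F'$ and over $F(\zeta_p)$;
\item $\bar\rho_g$ has a minimal modular lift and no vexing primes.
\end{itemize}
Then the $([F:\Q]+1)$-variable $p$-adic $L$-function of $g/F'$ divides the characteristic series of the dual ordinary Selmer group.

\begin{prop}\label{prop:norm}
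Let $L'/\Q$ be any finite Galois $p$-extension satisfying \eqref{unr} whose ramified primes split in $K$, and enlarge $S$ to contain them. For every irreducible representation $\rho$ of $\Gal(L'/\Q)$,
\[
\prod_b\theta^E(\rho^b)\,\theta^{E^K}(\rho^b)\doteq\prod_b\xi^E(\rho^b)\,\xi^{E^K}(\rho^b),
\]
where $\rho^b$ runs over the Galois conjugates of $\rho$. If $\dim\rho=1$, then $\theta^A(\rho)\doteq\xi^A(\rho)\neq0$ for both $A$.
\end{prop}

\begin{proof}
Let $\xi^{(2)}$ be the determinant family of the analogous Selmer complex over $K$, with $\Gamma_K$ in place of $\Gamma$. By \cite[\S\S3.6, 12.3]{SU} and \cite{Vat}, the hypothesis of Theorem~\ref{thm:an}(b) holds, and $\theta^{(2)}(1)\doteq\xi^{(2)}(1)$.

For $F\subset L'$, Wan's theorem applies to $f_F$ and $FK/F$. Indeed, $[F:\Q]$ and the number of primes above $\ell_0$ are odd, $E$ is semistable, and a minimal lift is obtained by base change from $\Q$. Determinants of Selmer complexes commute with specialization. So $\theta^{(2)}(\Ind_F^\Q1)$ divides $\xi^{(2)}(\Ind_F^\Q1)$ in $\cO[[\Gamma_K]][1/p]$.

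By \eqref{cong}, their reductions modulo $p$ are nonzero and agree up to a unit. Hence their quotient is a unit. By Artin induction, the same holds for every rational-valued character, in particular for $\sum_b\rho^b$. Specializing to $\Gamma$ gives the first claim.

If $\dim\rho=1$, then $\theta^A(\rho)\neq0$ by \cite{Ro}, and $\xi^A(\rho)$ divides $\theta^A(\rho)$ integrally by \cite[Thm.~17.4]{Ka} and \eqref{sur}. The first claim then forces equality.
\end{proof}

\subsection{Kolyvagin primes}

\subsubsection{Presentations}
For integers $1\leq j<m<k$, put
\[
\epsilon=p^{j+1},\qquad g=\begin{pmatrix}1&1\\\epsilon&1+\epsilon+p^m\end{pmatrix},\qquad\Lambda_j=(\Z/p^j)[G\times\Gamma/\Gamma^{p^j}],\qquad\bT_j=T_pA\otimes\Lambda_j.
\]
The ring $\Lambda_j$ is local and self-injective. We write $*$ for inversion of group elements, and for the resulting conjugate transpose of matrices. Everything in this subsection is done for both $A$ at once.

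A \emph{Kolyvagin prime} is a prime $q\notin S$, split completely in $KL$, with a Frobenius element $\sigma_q$ acting on $E[p^k]$ as $g$. Let $\tau_q$ be a generator of tame inertia. The values of a cocycle at $\sigma_q$ and $\tau_q$ give an isomorphism
\[
(a_q,b_q):\rH^1(\Q_q,\bT_j)\xrightarrow{\sim}\mathrm{coker}(g-1)\oplus\ker(g-1)=\Lambda_j^2.
\]
We choose $\tau_q$ so that the $\Lambda_j$-valued Tate pairing is $a_q(x)^*b_q(y)+b_q(x)^*a_q(y)$.

For a set $n$ of $t$ Kolyvagin primes, put $H(n)=\rH^1(C_{S\cup n}\otimes\Lambda_j)$. A \emph{presentation} of $n$ consists of a map $\sM:\Lambda_j^{s+t}\to\Lambda_j^s$ with kernel $H(n)$, and maps $a,b:\Lambda_j^{s+t}\to\Lambda_j^t$ extending $(a_q)$ and $(b_q)$. By self-injectivity, it is unique up to isomorphism, stabilization, and adding multiples of $\sM$ to $a$ and $b$. Hence the polynomial
\[
P_n(z)=\Det\begin{pmatrix}\sM\\za-b\end{pmatrix},\qquad z=\mathrm{diag}(z_q)_{q\in n},
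\]
is well defined up to the determinant of a unit. At $\rho$, it has degree at most $\dim\rho$ in each $z_q$. Its top coefficient $\delta_n=\Det\binom{\sM}{a}$ is an algebraic analogue of Kurihara's quantity.

Let $\Delta_n=(\Z/p^m)^t$ be the quotient of $\prod_{q\in n}\F_q^\times$ with basis $(\tau_q)$, and put $X_q=\tau_q-1$. For $w\in(1+p\Z_p)^n$, let $\Delta_w=\langle1+X\rangle$ be the cyclic quotient of order $p^m$ given by $X_q=(1+X)^{w_q}-1$.

\begin{lemma}\label{lem:pres}
Modulo the norm element of $\Delta_w$, the complex $C_{S\cup n}$ for the group $G\times\Delta_w$ is represented by a matrix with rows $\widetilde\sM$ and $X_q\tilde a_q-\fe_q\tilde b_q$ for $q\in n$. Here $(\widetilde\sM,\tilde a,\tilde b)$ lifts a presentation of $n$, and
\[
\fe_q=\tr(\sigma_q\mid T_pE)-\gamma_q^{-1}-q\gamma_q\in\Lambda,
\]
with $\gamma_q\in\Gamma$ the Frobenius at $q$. Moreover $\binom{\sM}{b}$ represents $C_S\otimes\Lambda_j$.
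\end{lemma}

\begin{proof}
Each $q$ is totally ramified in $\Delta_w$. So we may modify $\sigma_q$ by inertia to be trivial in $\Delta_w$, which does not change $a_q$. The second differential of the tame cochain complex is $(x,y)\mapsto(\sigma_q-1)y-X_qx$. One matrix entry of $\sigma_q-1$ is a unit. Cancelling it leaves a complex of ranks $1,2,1$ whose last map is $X_qa-\fe_qb$.

By Poitou--Tate duality and \eqref{sur}, the global $\rH^2$ surjects onto the sum of the local $\rH^2$ at $n$. So the localization map of complexes is split surjective in degree $2$, which gives the stated shape. The last rows vanish over $\Lambda_j$, so $\ker\sM=H(n)$. Imposing the unramified condition at $n$ gives the last claim.
\end{proof}

\begin{lemma}\label{lem:cheb}
For each $A$, let a linear form be given on a finite $\Lambda_j$-submodule $H^A\subset\rH^1(\Q,\bT^A_j)$. There are infinitely many Kolyvagin primes $q$ for which $a_q$ induces both forms.
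\end{lemma}

\begin{proof}
We argue as in \cite[\S3.6]{MR}. The field $\Omega=KL(E[p^k])$ has Galois group $\mathrm{GL}_2(\Z/p^k)\times G\times\{\pm1\}$. The scalar $-1$ shows that restriction to $G_\Omega$ is injective on each $H^A$. The image of $G_\Omega$ in $\bigoplus_A\mathrm{Hom}(H^A,\bT^A_j)$ is stable under $G_\Q$, hence under $M_2(\Lambda_j)^2$. Since $\Lambda_j$ is self-injective, this image is everything. Now apply Chebotarev's theorem to a suitable element above $(g,1,1)$.
\end{proof}

\subsubsection{Limits}
From now on a \emph{prime} means a choice of one Kolyvagin prime for each $(j,m,k)$. We take limits along a fixed non-principal ultrafilter, first in $k$, then in $m$, then in $j$. ``For large $j$'' and ``for large $m$'' refer to this ultrafilter.

Presentations can be taken of bounded size, so they converge to matrices over $\Lambda[G]$. We keep the notation $\sM,a,b,P_n,\delta_n$ for the limits. By Lemma~\ref{lem:pres}, $P_n(0)$ equals $\xi$ times the determinant of a unit.

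A sequence in $\cO$ has a limit in the Witt vectors of an ultrapower of the residue field. So we enlarge $\cO$ in this way at each limit, until the last paragraph of the paper. Proposition~\ref{prop:norm}, the congruence \eqref{cong} and coherence all pass to the limit.

After the limit in $k$, all the $\fe_q$ equal a single element $\fe$. It satisfies $\fe\doteq T^{2p^{m-1}}\pmod p$, and tends to $\epsilon$ as $m\to\infty$.

We cannot prescribe the value of $a_q$ on classes ramified at $q$ itself. The next lemma uses a Ramsey argument to get around this. Let $\mathbf1$ denote a column of ones.

\begin{lemma}\label{lem:add}
Let $n$ be a set of primes and $\beta\in\Lambda[G]^t$ a row vector. For each of the shapes {\rm(I)}, {\rm(II)} below, there is $\lambda\in\Lambda[G]$ with the following property. For every matrix $Y=-Y^*$ of size $r\leq3$ with zero diagonal, one can add $r$ primes to $n$ so that the new presentation is $(\sM\ \,0)$ together with
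\[
{\rm(I)}\quad a'=\begin{pmatrix}a&-\beta^*\mathbf1^*\\\mathbf1\beta b&\lambda+Y\end{pmatrix},\ b'=\begin{pmatrix}b&0\\0&1\end{pmatrix};\qquad
{\rm(II)}\quad a'=\begin{pmatrix}a&0\\\mathbf1\beta a&\lambda+Y\end{pmatrix},\ b'=\begin{pmatrix}b&-\beta^*\mathbf1^*\\0&1\end{pmatrix}.
\]
The data $\beta$ and $Y$ may be chosen separately for the two curves $A$.
\end{lemma}

\begin{proof}
Work at a fixed level $(j,m,k)$, in case (I). By Lemma~\ref{lem:cheb}, choose $q_1,q_2,\dots$ successively so that
\[
a_{q_i}=\beta b+\sum_{l<i}y_{il}b_{q_l}\quad\text{on }H(n\cup\{q_1,\dots,q_{i-1}\}),
\]
for any prescribed $y_{il}\in\Lambda_j$. Consider the local classes with $(a,b)=(-\beta^*,0)$ at $n$, with $(a,b)=(-y_{il}^*,0)$ at $q_l$, and with $b=1$ at $q_i$. They are orthogonal to $H(n\cup\{q_1,\dots,q_{i-1}\})$. By Poitou--Tate duality they come from a global class $e_i$, for some value $\lambda_i$ of $a_{q_i}(e_i)$. For any set $J$ of indices we then have $H(n\cup\{q_i\}_{i\in J})=H(n)\oplus\bigoplus_{i\in J}e_i\Lambda_j$. This has the required shape, except that the $\lambda_i$ may differ.

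Let $\mathcal G$ be a finite ordered complete graph, with edges labelled by the possible values of $y_{il}$, that contains every labelled triangle. Colour its $c$-th lexicographic power with $c$ colours. By induction on $c$, there is a monochromatic copy of $\mathcal G$. Prescribe the $y_{il}$ by such a power, and colour $q_i$ by $\lambda_i$. This gives one value of $\lambda$ for which every $Y$ occurs. Now pass to the limit.

In case (II), use $\beta a$ in place of $\beta b$, and $(0,-\beta^*)$ in place of $(-\beta^*,0)$.
\end{proof}

Call $n$ \emph{nondegenerate} if $\delta_n^A(1)\not\equiv0\pmod p$ for both $A$. Let $\mathcal E(\rho)$ be the product of the $\Lambda$-adic Euler factors of $E\otimes\rho$ at $S'=S\smallsetminus\{p\}$.

\begin{lemma}\label{lem:core}
There is a nondegenerate $n$ with the following property. For every irreducible $\rho\neq1$ and every $T_1\in\overline\Q_p$ with $v(T_1)>0$, there is a nondegenerate $n'\supset n$ such that $\delta_{n'}(\rho)/\mathcal E(\rho)$ is a unit at $T_1$.
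\end{lemma}

\begin{proof}
Write $H(\emptyset)=\ker M\subset\Lambda_j^s$. The kernel of $H(\emptyset)\to\rH^1(\Q,\bT_j)$ is $\rH^0(\Q_p,T_p\widetilde E\otimes\Lambda_j)$. It is killed by the ideal $\mathfrak a=(T,\alpha^{|G|}-1)$, which has finite index in $\Lambda$. Choose $2s$ primes whose forms $a_q$ are the $s$ coordinates multiplied by the two generators of $\mathfrak a$.

The common kernel of $\sM,a,b$ is then killed by $\mathfrak a$. By self-injectivity, the limit map $(\sM,a,b)$ is split injective away from $\mathfrak a$. By Poitou--Tate duality, $\mathrm{coker}\,\sM$ maps onto $\bigoplus_{\ell\in S'}\rH^2(\Q_\ell,\bT_j)$ with kernel killed by $\mathfrak a^2$. In the limit this has two consequences. Over $\F_p((T))$, with $G$ acting trivially, $\sM$ is surjective. Over the local ring at $T_1$, $\rho(\sM)$ is a surjection followed by a square matrix of determinant $\mathcal E(\rho)$.

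Consider the residue field at any of these points, and let $U$ be the kernel of the surjection there. The map $(a,b)$ is injective on $U$, and we need $a|_U$ to be bijective. Apply Lemma~\ref{lem:add}(I) with $Y=\left(\begin{smallmatrix}0&y\\y&0\end{smallmatrix}\right)$ and $y^*=-y$. If $\lambda\pm y$ are invertible, the new corank is that of
\[
a+2\beta^*(\lambda+y)^{-1}\beta b\quad\text{on }U.
\]
If $a|_U$ is singular, then for general $\beta$ the map $\beta b$ is nonzero on its kernel, and $\beta^*$ has nonzero image in its cokernel. The values of $y$ are Zariski dense in the matrix algebra at each of our points. (At $T_1$ this holds because $\rho\not\cong\rho^\vee$, as $|G|$ is odd.) So a general $y$ lowers the corank wherever it is positive, and keeps it zero elsewhere.

Repeating this for the two points in characteristic $p$ gives $n$. Continuing with $T_1$ included gives $n'$.
\end{proof}

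Apply Theorem~\ref{thm:an}(a) to the group $G\times\Delta_n$ and the set $S\cup n$. Using the subgroups $H\times\Delta_n$, we get elements $\Theta_n^A(\rho)$ with coefficients in $\Lambda_\cO[\Delta_n]$. In the limit they form a coherent family over $\Lambda_\cO[[X_q:q\in n]]$. After the limit in $m$, the interpolation formula gives
\begin{equation}\label{euler}
\Theta_n(\rho)|_{X_q=0}=\mathcal E_q^{\dim\rho}\,\Theta_{n\smallsetminus q}(\rho),\qquad\mathcal E_q\equiv-\epsilon\pmod{\epsilon(X)+(X)^2},
\end{equation}
where $(X)$ is the ideal generated by the variables.

\begin{lemma}\label{lem:modp}
If $n$ is nondegenerate, then in the limit $\Theta_n(1)\equiv\vartheta_n\prod_qX_q$ modulo $p$ and $(X)^{t+1}$, with $\vartheta_n\doteq\delta_n(1)\pmod p$.
\end{lemma}

\begin{proof}
The shape follows from \eqref{euler} by induction on $t$. By Lemma~\ref{lem:pres}, the algebraic determinant for $w=1$ is a unit times $\delta_n(1)X^t$ modulo $(p,X^{t+1})$. By Proposition~\ref{prop:norm}, the two have the same valuation at $(T,X)=(T_1,\zeta-1)$ for $1\neq\zeta\in\mu_{p^\infty}$. Take $\zeta$ of large order, and $v(T_1)$ much smaller than $v(\zeta-1)$.
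\end{proof}

\subsection{Descent computations}

\begin{thm}\label{thm:der}
Let $n$ be nondegenerate, and let $\rho$ be irreducible of dimension $d$. For $I\subset n$, let $P_{n,I}(\rho)$ be the coefficient of $\prod_{q\in I}z_q^d$ in $P_n(\rho)$. There is an element $u(\rho)$ in the fraction field of $\Lambda_\cO[\varpi]$ such that, in the limit,
\[
\Theta_I(\rho)\equiv(-1)^{d|n\smallsetminus I|}\,u(\rho)\,P_{n,I}(\rho)\prod_{q\in I}X_q^d\pmod{(X)^{d|I|+1}}
\]
for all $I\subset n$.
\end{thm}

\begin{proof}
Adding primes as in Lemma~\ref{lem:add} and setting the new variables to $0$ changes $P_n$ only by the sign in the statement. So we may enlarge $n$. We shall work at the points $T_0=p^{1/i}$, for $i$ large.

\emph{Step 1: three more primes.} Apply Lemma~\ref{lem:add}(II) with $r=3$. Take $\beta=0$ for $E^K$, and $\beta\in p\Lambda[G]^t$ for $E$. Let $z_1,z_2,z_3$ be the new variables. We choose $\beta$ so that, whatever $\lambda$ and $Y$ are,
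\begin{equation}\label{connected}
\text{every irreducible factor of the new polynomial at $(\rho,T_0)$ involves one of $z_1,z_2,z_3$.}
\end{equation}
A factor involving none of them would divide $P_n(\rho)(T_0)$, with multiplicity at most $d$. So at a general point of its zero locus, $\binom{\sM}{za-b}$ has corank at most $d$. Since $\delta_n(\rho)(T_0)\neq0$, the map $a$ is injective on the kernel there, and the last block of rows maps onto the cokernel.

Put $z_1=z_2=z_3=x$ and eliminate the new coordinates. This adds $3x\beta^*\beta a+O(x^2)$ to $za-b$. The resulting determinant is nonzero if $\beta^*\beta a$ maps the kernel isomorphically to the cokernel. The specialization of $\Lambda[G]$ at $(\rho,T_0)$ is irreducible and not self-dual, so the values of $(\beta,\beta^*)$ are Zariski dense among all pairs. The condition therefore holds on a dense open set of $\beta$. By Baire's theorem, one $\beta$ gives \eqref{connected} for all $T_0$.

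Let $\gamma$ generate $\Gamma$ and put $s=\gamma-\gamma^{-1}$. Take $Y^A=c^AY_0$, where $c^A=(c^A)^*\in\Lambda$ and
\[
Y_0=\begin{pmatrix}0&1&s-1\\-1&0&1\\s+1&-1&0\end{pmatrix}.
\]
Over $\F_p[[T]]$ we have $\det Y_0=2s$. Two eigenvalues of $Y_0$ are units. The third, $y_0$, is a nonzero non-unit, whose left and right eigenvectors are $(1,1,1)$ modulo $T$. Modulo $p$ and at the trivial representation, the new polynomial is
\[
\bar P^A=P_n^A(1)\cdot\det\bigl(\mathrm{diag}(z_1,z_2,z_3)(\lambda^A+c^AY_0)-1\bigr).
\]
Put $z_0=(\lambda^E+c^Ey_0)^{-1}\in\F_p((T))$. For general $c^{E^K}$, and then general $c^E$, the following hold.
\begin{itemize}
\item The enlarged set is nondegenerate.
\item $\bar P^A(iz_0,\dots,iz_0)\neq0$ for $i\in\F_p^\times$, unless $(A,i)=(E,1)$.
\item $\bar P^E$ vanishes at $(z_0,\dots,z_0)$. Its differential there is a nonzero multiple of a form congruent to $dz_1+dz_2+dz_3$ modulo $T$.
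\end{itemize}
Rename the enlarged set $n$ and its cardinality $t$. Lift $z_0$ to $T^\Z\Lambda^\times$.

\emph{Step 2: a branch of the zero locus.} Let $\tau=v(T)$. We write $O(\tau)$ for a quantity bounded by a multiple of $\tau$ that is independent of $j$ and $m$. Take $h$ large, then $\tau_0$ small, and let $0<\tau\leq\tau_0$. Use the coordinates $z_q=z_0+T^hu_q$, with $v(u_q)\geq0$. By \eqref{cong} and Step 1,
\begin{equation}\label{reduction}
\text{$P_n(\rho)$, divided by its largest coefficient, reduces to a multiple of $(u_1+u_2+u_3)^d$.}
\end{equation}
Fix $w$, and work after the limit in $k$, with $j$ and $m$ large. Lift the matrix of Lemma~\ref{lem:pres} to $\Lambda[G][[X]]$, keeping its shape, and let $\Xi^A_\rho(T,X)$ be its determinant at $\rho$. Write $\Theta^A_\rho(T,X)$ for the image of $\Theta_n^A(\rho)$ under $\Delta_n\to\Delta_w$, lifted to a polynomial in $X$. Put
\[
F^A_\rho(z)=\fe^{-td}\,\Xi^A_\rho(T,\fe z),\qquad D_T=\{z:v(z-z_0)\geq h\tau\}.
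\]
Up to a unit, $F^A_\rho(z)$ is $\bar P^A(z,\dots,z)^d$. The error terms are divisible by $\varpi$, by $\fe z$, or by a power of $T$ that tends to infinity with $j$. Hence:
\begin{itemize}
\item[(D1)] $F^E_\rho$ has exactly $d$ zeros in $D_T$. They are the roots of a monic polynomial $Q(T,z)$, whose coefficients are analytic on the annulus $0<\tau\leq\tau_0$.
\item[(D2)] $v(F_1^E(z)-F_1^E(z'))=v(z-z')+O(\tau)$ for $z,z'\in D_T$.
\item[(D3)] $v(F_1^A(iz))=O(\tau)$ for $z\in D_T$ and $0<i<p$, unless $(A,i)=(E,1)$.
\end{itemize}

\emph{Step 3: torsion points on the branch.} Put $v_0=v(\varpi)/d$. Choose $c$ so that every $\eta\in\mu_{p^\infty}$ with $v(\eta-1)\geq v_0/2$ lies in $\mu_{p^c}$. Choose $m_0$ large in terms of $c,t,v_0$ and $|G|$. Let $\zeta$ have order between $p^{m_0}$ and $p^m$, and suppose that $Q(T_1,z)=0$ and $\fe(T_1)z=\zeta-1$. Then $v(\zeta-1)=2p^{m-1}\tau+O(\tau)$, so terms $O(\tau)$ are negligible compared with $v(\zeta-1)$.

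Let $b\in\Z_p^\times$, and suppose that $\Theta^A_{\rho^b}(T_1,\zeta^b-1)=0$. By \eqref{cong} and the last part of Proposition~\ref{prop:norm},
\[
v\bigl(\Xi_1^A(T_1,\zeta^b-1)\bigr)\geq v_0.
\]
Likewise $v(\Xi^E_1(T_1,\zeta-1))\geq v_0$. The point $z'=(\zeta^b-1)/\fe$ lies in $iD_{T_1}$, where $i\equiv b\pmod p$. Since $(t+1)v(\zeta-1)<v_0/2$, (D3) forces $A=E$ and $i=1$. Then (D2) gives $v(\zeta^b-\zeta)\geq v(z'-z)\geq v_0/2$. So $\zeta^{b-1}\in\mu_{p^c}$, and hence $\rho^b=\rho$.

Put $\Theta'(T,X)=\prod_{\eta\in\mu_{p^c}}\Theta_\rho(T,\eta(1+X)-1)$. By the first part of Proposition~\ref{prop:norm}, we conclude that
\[
\mathrm{ord}_{T_1}\Theta'(T,\zeta-1)\geq\mathrm{ord}_{T_1}Q\bigl(T,(\zeta-1)/\fe\bigr).
\]
Let $\omega(X)=\prod_\zeta(1+X-\zeta)$, the product over all $\zeta$ as above. The inequality shows that, on the curve $Q=0$ with its multiplicities,
\[
\Theta'(T,\fe z)=\omega(\fe z)\cdot\phi
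\]
for an analytic function $\phi$.

\emph{Step 4: the maximum principle.} Write $\phi$ as a polynomial of degree $<d$ in $(z-z_0)/T^h$. Its coefficients are analytic on the annulus. Weierstrass division bounds them on any circle over which $\omega(\fe z)$ has constant valuation on $D_T$.

As $\tau\to0$, that valuation tends to $0$. For fixed $\tau$ and large $m$, it equals $m-m_0+1$. So the coefficients of $\phi$ have valuation at least $-o(1)$ as $\tau\to0$, and at least $-(m-m_0+1)$ at $\tau=\tau_0$. Let $v(T_0)\leq\tau_0/2$. By the three circles theorem, their valuation at $T_0$ is at least $-(m-m_0+1)/2$. Thus the remainder of $\Theta'(T_0,\fe z)$ modulo $Q$ tends to $0$ with $m$. After the limit in $m$, therefore, $Q(T_0,z)$ divides $\Theta'(T_0,\epsilon z)$ on $D_{T_0}$.

The factors with $\eta\neq1$ have no zeros there for large $j$. Indeed, modulo $\epsilon$ we have $\Xi^A_{\rho^b}=\prod_qX_q^d\cdot\Det_{\rho^b}\binom{\widetilde\sM}{\tilde a}$. By nondegeneracy, the valuation of this at $(T_0,\eta^b-1)$ is bounded independently of $j$, once $v(T_0)$ is small. By Proposition~\ref{prop:norm}, so is that of $\Theta_\rho(T_0,\eta-1)$, whereas $\epsilon z\to0$. Hence
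\begin{equation}\label{divides}
Q(T_0,z)\ \text{divides}\ \Theta_\rho(T_0,\epsilon z)\ \text{on}\ D_{T_0}.
\end{equation}

\emph{Step 5: the limit in $j$.} Substitute $T=T_0$ and $X_q=\epsilon z_q$ in $\Theta_n(\rho)$, divide by the largest coefficient, and let $j\to\infty$. By Lemma~\ref{lem:modp} and \eqref{cong}, the coefficient of $\prod X_q^d$ has bounded valuation at $T_0$. So the limit is a nonzero polynomial $P^{\rm an}$ of degree at most $td$.

Write $P=P_n(\rho)(T_0)$. By \eqref{divides}, on each line $z\mapsto(w_qz)_q$, the polynomial $P^{\rm an}$ vanishes at the zeros of $P$ in $D_{T_0}$, with multiplicity.

Let $P'$ be an irreducible factor of $P$. By \eqref{reduction}, it reduces to a multiple of $(u_1+u_2+u_3)^e$, with $e\leq\deg_{z_i}P'$ for $i=1,2,3$. Summed over all factors, the exponents give $d\geq\deg_{z_i}P$. Hence $e=\deg_{z_i}P'$, and $e>0$ by \eqref{connected}. So $P'$ has a zero in $D_{T_0}$ on each of our lines.

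The directions $w$ are Zariski dense. Away from the origin, a general line through the origin meets the components of $PP^{\rm an}=0$ transversally and at distinct points. It follows that $P$ divides $P^{\rm an}$. As $\deg P=td$, the two are proportional.

The normalizing coefficient therefore has the size of $\epsilon^{td}$, and
\[
\lim_j\epsilon^{-td}\,\Theta_n(\rho)(T_0,\epsilon z)=u(\rho)(T_0)\cdot P(z).
\]
Here $u(\rho)$ is the limiting coefficient of $\prod X_q^d$ divided by $\delta_n(\rho)$. Set $z_q=0$ for $q\notin I$ and use \eqref{euler}. This gives the stated congruence at infinitely many $T_0$, and hence identically.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Fix $n$ as in Lemma~\ref{lem:core}. By Theorem~\ref{thm:der} for $I=\emptyset$, we may choose $M$ so that
\begin{equation}\label{ratio}
\theta(\rho)=u(\rho)\,\xi(\rho)
\end{equation}
for all irreducible $\rho$. By the case $I=n$, $u(\rho)$ does not change when $n$ is enlarged to $n'$.

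We first show that each $u(\rho)$ is a unit. For $\rho=1$ this is Proposition~\ref{prop:norm}, so let $\rho=\Ind_F^\Q\chi\neq1$. For a Dirichlet character $\psi$ unramified at $S$, the Hilbert newform $f_F\otimes\chi\psi$ is ordinary, so its primitive $p$-adic $L$-function is bounded \cite{Da}. Hence $\theta(\rho\psi)$ is divisible by $\mathcal E(\rho\psi)$, which is nonzero modulo the maximal ideal of the coefficients. By Weierstrass division, the same divisibility holds over the group ring of $\Delta_{n'}$, and so in the limit.

The leading coefficient $u(\rho)\delta_{n'}(\rho)$ of $\Theta_{n'}(\rho)$ is therefore divisible by $\mathcal E(\rho)$. By Lemma~\ref{lem:core}, $u(\rho)$ has no pole in the open unit disc. By Lemma~\ref{lem:modp} and \eqref{cong}, the reductions of $u(\rho)\delta_n(\rho)$ and $\delta_n(\rho)$ modulo $\varpi$ are nonzero and agree up to a unit. So $u(\rho)\in\Lambda_\cO[\varpi]^\times$.

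We now show that $u$ is a determinant. Set every $X_q$ equal to $X$, so that $\Theta_n$ is a coherent family over $\Lambda_\cO[[X]]$. By Theorem~\ref{thm:der},
\[
\Theta_n=\Det(X^t)\cdot\Theta^\flat
\]
for a family $\Theta^\flat$ over $\Lambda_\cO[[X]]$ whose value at $X=0$ is $u\cdot\delta_n$.

Let $R_1\subset R_2$ be the $p$-adic completions of the localizations of $\Lambda_\cO[[X]]$ at $(p,X)$ and at $(p)$. Let $R_0$ be that of $\Lambda_\cO$ at $(p)$. Then $\Theta_n$ is a family of units over $R_2$. By Proposition~\ref{prop:K1}(a), $\Theta^\flat$ satisfies (T) and has integral logarithm over $R_2$. It is already a family of units over $R_1$, and $R_1/p$ injects into $R_2/p$. So both properties hold over $R_1$.

Setting $X=0$, they hold for $u\cdot\delta_n$ over $R_0$. The matrix $\binom{\sM}{a}$ is invertible over $R_0[G]$, so they hold for $u$ over $R_0$. Each $u(\rho)$ is a unit of $\Lambda_\cO[\varpi]$, and $R_0\cap\Lambda_\cO[1/p]=\Lambda_\cO$. Hence $u$ is a family of units over $\Lambda_\cO$ with the same two properties. By Proposition~\ref{prop:K1}(b), $u=\Det(x)$ for some $x\in\Lambda_\cO[G]^\times$, and \eqref{ratio} becomes
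\[
\theta=\Det(x)\cdot\xi.
\]

It remains to return to $\cO=W(\overline\F_p)$. Modulo each power of $(p,T)$, the solutions $x$ of this equation form a torsor under an algebraic group over $\overline\F_p$. These torsors have points over an extension field, hence over $\overline\F_p$. The images in their inverse system stabilize, so there is a solution over $W(\overline\F_p)$. Adding a trivial summand to $M$ if necessary and multiplying one row by $x$ gives the matrix required by Conjecture~\ref{conj}.\qed

\end{document}
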